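\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\tY}{\widetilde Y}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\Bp}{\mathrm B^+_{\mathrm{dR}}}
\newcommand{\Bd}{\mathrm B_{\mathrm{dR}}}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spa}{Spa}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
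\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{Crystalline local systems and algebraicity of proper formal schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth proper $p$-adic formal scheme carrying a geometrically semisimple crystalline local system whose period map is immersive at one point. We show that the generic fiber of $X$ is bimeromorphic to a projective variety of general type, and that it is projective if the period map is immersive everywhere. The proof constructs semipositive metrics on the Griffiths line bundle from the $\Bp$-lattice of the local system and the slope decomposition of its $F$-isocrystal. We also prove an algebraicity criterion for de Rham local systems on proper rigid spaces with arbitrary reduction.
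\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a finite extension of $\QQ_p$ with residue field $k$, and let $C$ be the completion of an algebraic closure of $K$. Crystalline local systems are the $p$-adic counterparts of variations of Hodge structure. Guo--Reinecke \cite{GR} classified them by prismatic $F$-crystals and showed that they are stable under smooth proper direct images. Their results apply to formal schemes over $\cO_K$ that need not come from algebraic geometry.

There are many such formal schemes, even with projective special fiber. For instance, a very general lift of an ordinary abelian surface is not algebraic. This raises the question of which crystalline local systems can live on a non-algebraic proper formal scheme. In complex geometry the Hodge metric imposes a strong restriction.

\begin{theorem}[{\cite{Gri70,Siu84,Zuo00,BC20}}]\label{complex}
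A compact connected complex manifold carrying a polarized variation of Hodge structure whose period map is immersive at one point is bimeromorphic to a projective variety of general type.
\end{theorem}

Our main result is a $p$-adic version of this statement. Semisimplicity of the monodromy takes the place of the polarization.

\begin{maintheorem}\label{A}
Let $X$ be a smooth proper formal $\cO_K$-scheme with connected geometric generic fiber $X_C$. Let $T$ be a crystalline $\ZZ_p$-local system on $X_\eta$ such that $T[1/p]$ is semisimple on $X_C$. Let $\theta$ be its Kodaira--Spencer map and $\lambda$ its Griffiths line bundle.
\begin{enumerate}
\item If $\theta$ is injective at one point, then $\lambda$ is big and $X_C$ is bimeromorphic to a projective variety of general type.
\item If $\theta$ is injective at every point, then $\lambda$ is ample and $X_\eta$ is projective.
\end{enumerate}
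\end{maintheorem}

There is no condition on $p$, on the ramification of $K$, or on the Hodge--Tate weights. The special fiber need not be projective, and nothing is assumed about $\theta$ modulo $p$.

For rigid spaces with arbitrary reduction, a different and more elementary argument gives the following. It applies in particular to the flat bundle of any de Rham local system.

\begin{maintheorem}\label{B}
Let $Y$ be a smooth proper connected rigid space over $C$, and let $(E,\nabla,\Fil^\bullet)$ be a filtered flat bundle on $Y$ whose Kodaira--Spencer map is injective at one point. Let $\mathfrak g\subset\End(E)$ be the flat subbundle given by the Lie algebra of the differential Galois group. Then either $Y$ is bimeromorphic to a projective variety, or some flat ideal of $\mathfrak g$ lies in $\Fil^{-1}\End(E)$ and not in $\Fil^0\End(E)$.
\end{maintheorem}

For semisimple $\mathfrak g$, the second alternative is the situation of a Shimura variety, where Griffiths transversality imposes no condition on one of the simple factors. Theorem \ref{A} covers this case as well. Its proof, combined with the relative comparison theorem of \cite{GR}, also gives a statement about families.

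\begin{maincorollary}\label{C}
Let $f\colon X'\to X$ be a smooth proper morphism of smooth proper formal $\cO_K$-schemes, with $X_C$ connected. If the Kodaira--Spencer map of $R^if_{\mathrm{dR},*}\cO$ is injective at one point of $X_\eta$ for some $i$, then $X_C$ is bimeromorphic to a projective variety of general type.
\end{maincorollary}

The family need not be polarized. Over the complex numbers the unpolarized statement fails for twistor families of K3 surfaces.

\begin{remark}
We comment on earlier work. Theorem \ref{complex} rests on the curvature computation of Griffiths and on Siu's solution of the Grauert--Riemenschneider conjecture; see \cite{BBT23} for the algebraicity of period images. In $p$-adic geometry, the idea of using the Hodge--Tate period map to construct positive formal models of Hodge bundles is due to Scholze \cite{Sch15}. Its relation to Newton strata was found by Caraiani--Scholze \cite{CS17}. Both papers concern Shimura varieties, where algebraicity and ampleness are known in advance; here they are the conclusion. The passage from bigness to general type follows Viehweg--Zuo \cite{VZ02}. The proof of Theorem \ref{B} adapts the principle that geometric structures on manifolds with few meromorphic functions have many local symmetries; see Dumitrescu \cite{Dum11}.
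\end{remark}

\begin{remark}
Our results fall short of a $p$-adic version of Theorem \ref{complex} for all de Rham local systems. In the second alternative of Theorem \ref{B}, we prove algebraicity only for local systems pulled back from a crystalline one on a smooth formal scheme (Theorem \ref{peak}).
\end{remark}

\subsection*{Dramatis personae}

A crystalline local system $T$ of rank $r$ is associated with an $F$-isocrystal $\cE$ on the special fiber $X_s$ and a filtered flat bundle $(E,\nabla,\Fil^\bullet)$ on $X_\eta$ \cite[\S2]{GR}. Filtrations are by subbundles and satisfy Griffiths transversality. The \emph{Kodaira--Spencer map} is
\[
\theta=\gr\nabla\colon \mathcal T_{X_\eta}\longrightarrow\bigoplus_j\Hom(\gr^jE,\gr^{j-1}E).
\]
On a small polydisc, horizontal sections trivialize $E$, and the filtration defines a \emph{period map} to a flag variety. Its derivative is $\theta$.

Put $d_j=\operatorname{rk}\Fil^jE$ and $Q(-)=\bigotimes_j\bigwedge^{d_j}(-)$, where $j$ runs over the integers with $0<d_j<r$. The \emph{Griffiths line bundle} is
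\[
\lambda=\bigotimes_j\det\Fil^jE\subset Q(E).
\]
A line bundle on a smooth proper connected rigid space of dimension $n$ is \emph{big} if some power has $n+1$ sections whose $n$ ratios are algebraically independent. In that case the space is bimeromorphic to a projective variety, by Stein factorization and GAGA.

\begin{example}
Semisimplicity cannot be dropped from Theorem \ref{A}. Let $A$ be a formal abelian scheme whose geometric generic fiber is not algebraic. The tower of multiplications by $p^m$ defines a crystalline extension
\[
0\to T_pA\to T\to\ZZ_p\to0
\]
on $A_\eta$. Its Kodaira--Spencer map is injective everywhere, and $\lambda$ is trivial.
\end{example}

\subsection*{Strategy of the proof}

Let $\tY\to X_C$ be the tower trivializing $T$. The Hodge--Tate filtration gives sections generating $\lambda$ on $\tY$, and hence nef formal models of $\lambda$. This does not show that $\lambda$ is big. Indeed, the Hodge--Tate period map can be locally constant where $\theta$ is an isomorphism, as on the ordinary locus of a modular curve.

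We therefore fix a point $y_0$ and study the compact sublevel sets around $y_0$ of all semipositive metrics on $\lambda$. We call them \emph{wells}. A well can be cut down by any plurisubharmonic function defined near it. If some well lies over a polydisc, then $\lambda$ is big. We reach such a well in two steps.

First, we construct wells shrinking to the locus where the $\Bp$-lattice of $T$ equals the lattice at $y_0$. The coordinates of this lattice are not functions. However, their Teichm\"uller coefficients are well defined up to a small relative error, and this suffices.

Second, we choose $y_0$ over a closed Newton stratum. This stratum is proper, so the theory of weights splits the slope filtration on it. The splitting gives flat frames of $E$ near a small well, unique up to an arbitrarily small compact group. In these frames the Hodge filtration defines a plurisubharmonic function. Since the period map is immersive at $y_0$, this function cuts the well down to one over a polydisc.

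\subsection*{Outline}

Section \ref{sec2} develops semipositive metrics and the criterion for bigness. Section \ref{sec3} treats the $\Bp$-lattice, and Section \ref{sec4} constructs the flat frames. We prove Theorem \ref{A} and Corollary \ref{C} in Section \ref{sec5}, and Theorem \ref{B} in Section \ref{sec6}.

\subsection*{Notation and conventions}

Formal schemes are $p$-adic, separated and of finite type. Isocrystals are convergent. Tate twists are trivialized over $C$. We use diamonds and the $v$-topology as in \cite{Sch17}, and resolution of singularities for rigid spaces in characteristic zero. We put $\varpi=p^\flat$ and $\xi=p-[\varpi]$, and normalize absolute values on tilts by $|x|=|x^\sharp|$.

\section{Semipositive metrics on pro-\'etale towers}\label{sec2}

Let $Y$ be a smooth proper connected rigid space over $C$ of dimension $n\geq1$, and let $T$ be a $\ZZ_p$-local system on $Y$. Let $Y_m\to Y$ be the finite \'etale cover parametrizing bases of $T/p^m$, and put $\tY=\lim_mY_m$.

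We write $[\tY]$ for the inverse limit of the Berkovich spaces of the $Y_m$. It is a compact Hausdorff quotient of $|\tY|=\lim_m|Y_m|$. We identify an open subset of $[\tY]$ with its preimage in $\tY$.

A \emph{geometric point} $y$ is a point of $\tY$ with values in a complete algebraically closed extension $C_y$ of $C$. In this context, $R$ always denotes a valuation ring with
\[
\cO_C+\mathfrak m_{C_y}\subset R\subset\cO_{C_y}.
\]
These correspond to the valuation rings of the residue field $\kappa_y$ that contain $\bar k$. By properness, $y$ extends uniquely to $\Spa(C_y,R)\to\tY$. Every point of $|\tY|$ is the image of the closed point of such a map.

\subsection{Metrics}

The following is a version of semipositive model metrics \cite{Zha95} suited to $\tY$.

\begin{definition}
Let $M$ be a line bundle on $Y$ and let $V\subset[\tY]$ be open. A \emph{family of lattices} $\cL$ over $V$ assigns to each pair $(y,R)$ with $y\in V$ a free $R$-submodule $\cL(y,R)\subset M_y$ of rank one, compatibly with extensions of $(C_y,R)$.
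\begin{enumerate}
\item It is a \emph{metric} if, locally on $|\tY|$, some power $\cL^{\otimes e}$ is generated by a generator of $M^{\otimes e}$ defined on an open subset of some $Y_m$.
\item A metric is \emph{semipositive} if for each $y$ there is a finite subset $S_y\subset M_y$ that generates $\cL(y,R)$ for all $R$ simultaneously. Elements of non-maximal norm are redundant, so we may take all elements of $S_y$ to have the same norm.
\item The point $y$ is a \emph{peak} if the residues of the ratios of such a set $S_y$ generate a field of transcendence degree at least $n$ over $\bar k$.
\end{enumerate}
A semipositive metric $g$ on $\cO_Y$ is called a \emph{semipositive function}. It defines a continuous function $|g|\colon V\to\mathbf R_{>0}$ by $|g|(y)=\max_{s\in S_y}|s|$.
\end{definition}

\begin{lemma}\label{descent}
Let $\cL$ be a family of lattices that is generated, after pullback to a $v$-cover of $V$, by finitely many sections of $M\otimes\hO$. Then $\cL$ is a metric.
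\end{lemma}

\begin{proof}
Let $u\in|\tY|$ lie over $V$, and trivialize $M$ near $u$. The value group of the completed algebraic closure of the residue field at $u$ is the divisible hull of the value group at $u$. Hence there are $e\geq1$ and a unit $h$ near $u$, defined at finite level, that generates $\cL^{\otimes e}$ at $u$. The locus where $h$ generates $\cL^{\otimes e}$ has open preimage in the $v$-cover. It is therefore open, since $v$-covers induce quotient maps \cite[Prop.~12.9]{Sch17}.
\end{proof}

In particular, finitely many sections of $M\otimes\hO$ on $V$ without a common zero generate a semipositive metric. Sums and tensor products of semipositive metrics are semipositive. So are positive rational powers of semipositive functions, because $C_y$ is algebraically closed and $R$ is a valuation ring. Finally, semipositive metrics glue along open covers of $[\tY]$.

\subsection{A criterion for bigness}

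\begin{proposition}\label{big}
If $M$ has a semipositive metric over $\tY$ with a peak, then $M$ is big.
\end{proposition}

\begin{proof}
We may replace $M$ and the metric by a power. By quasi-compactness, the metric is then given by generators of $M$ on a finite cover of some $Y_m$ by quasi-compact opens, with transition functions in $(\cO^+)^\times$. By \cite{BL93}, it comes from a line bundle $\cM$ on a flat formal model $\cY$ of $Y_m$. This model is proper \cite{Tem00}.

\emph{Step 1: positivity on the special fiber.} Let $\Gamma\subset\cY_s$ be an integral closed subscheme, and choose a geometric point $y$ specializing to its generic point. The elements of $S_y$ reduce to vectors $\bar s_0,\dots,\bar s_N\in\cM\otimes\kappa_y$. They generate the pullback of $\cM|_\Gamma$ to every valuation ring of $\kappa_y/\bar k$.

These vectors are defined over a finitely generated extension $\kappa\subset\kappa_y$ of $\bar k(\Gamma)$. Let $\Gamma'\to\Gamma$ be a normal proper model of $\kappa$. Every point of $\Gamma'$ is the center of a valuation of $\kappa$, and every such valuation extends to $\kappa_y$. Thus the $\bar s_i$ have no poles on $\Gamma'$ and generate the pullback of $\cM$ everywhere.

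Taking $\Gamma$ to be a curve shows that $\cM|_{\cY_s}$ is nef. Now take $y$ to be a peak and $\Gamma$ the closure of its specialization. The morphism $\Gamma'\to\mathbf P^N$ has image of dimension at least $n$, so $\cM^n$ has positive degree on some $n$-dimensional subvariety of $\Gamma'$. By the projection formula, $\dim\Gamma=n$ and $(\cM^n\cdot\Gamma)>0$.

\emph{Step 2: lifting sections.} By nefness,
\[
h^i(\cY_s,\cF\otimes\cM^j)=O(j^{n-1})\qquad(i>0)
\]
for every coherent sheaf $\cF$ \cite[VI.2.15]{Kol96}. The complex $R\Gamma(\cY,\cM^j)$ is perfect over $\cO_C$. Hence the sections on $\cY_s$ that lift to $\cY$ form a subspace of codimension at most $h^1(\cY_s,\cM^j)$. The cokernel of restriction from $\cY_s$ to $\Gamma$ also has dimension $O(j^{n-1})$. So the image $H_j$ of $H^0(\cY,\cM^j)$ in $H^0(\Gamma,\cM^j)$ has dimension at least $cj^n$ for some $c>0$ and all large $j$.

A flag valuation on a projective birational model of $\Gamma$ maps $H_j\setminus0$ onto $\dim H_j$ points of $\ZZ^n$, lying in a box of side $O(j)$ \cite[\S1]{LM09}. For large $j$ these points do not lie in an affine hyperplane. Thus $H_j$ contains $n+1$ sections with algebraically independent ratios.

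Lift these sections to $\cY$. Their ratios are algebraically independent over $C$ on the component of $Y_m$ containing $y$: a relation could be scaled to have Gauss norm one and then reduced at $y$. The section ring of this component is integral over that of $Y$, so $M$ is big.
\end{proof}

\subsection{Wells}

Fix a point $y_0\in\tY(C)$.

\begin{definition}
A compact subset $W\subset[\tY]$ is a \emph{well} for $M$ if there are a semipositive metric $\cL$ on $M$ over $\tY$, an open set $V\supset W$, a generator $\sigma$ of $M\otimes\hO$ on $V$, and a real number $\eta$ such that $\psi=|\cL/\sigma|$ satisfies
\[
W=\{y\in V:\psi(y)\leq\eta\},\qquad\psi(y_0)<\eta.
\]
\end{definition}

\begin{lemma}\label{cut}
Let $W$ be a well.
\begin{enumerate}
\item An open and closed subset of $W$ containing $y_0$ is a well.
\item If $g$ is a semipositive function on a neighborhood of $W$ and $|g|(y_0)<\kappa$, then $W\cap\{|g|<\kappa\}$ contains a well.
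\end{enumerate}
\end{lemma}

\begin{proof}
For (1), remove the complementary compact subset of $W$ from $V$.

For (2), shrink $V$ so that $g$ is defined on it. Choose $c\in C$ with $\psi(y_0)<|c|<\eta$. For a small positive rational $\epsilon$ we have
\[
\psi(y_0)<|c||g|^\epsilon<\eta\quad\text{on }W.
\]
Let $V'\subset V$ be the open neighborhood of $W$ where $|c||g|^\epsilon<\eta$. Define
\begin{equation}\label{max}
\cL'=\cL+c\,g^\epsilon\sigma\ \text{ over }V',\qquad
\cL'=\cL\ \text{ over }[\tY]\setminus W.
\end{equation}
The two definitions agree on $V'\setminus W$, where $\psi>\eta$. So $\cL'$ is a semipositive metric, and $|\cL'/\sigma|=\max(\psi,|c||g|^\epsilon)$ on $V'$. Choose
\[
|c||g|(y_0)^\epsilon<\eta'<\min(\eta,|c|\kappa^\epsilon).
\]
Then $\{|\cL'/\sigma|\leq\eta'\}$ is a closed subset of $W$, and it is the required well.
\end{proof}

\begin{proposition}\label{disc}
If the image of a well in $Y$ lies in an open polydisc, then $M$ has a semipositive metric over $\tY$ with a peak.
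\end{proposition}

\begin{proof}
Let $w_1,\dots,w_n$ be coordinates on the polydisc, centered at the image of $y_0$. Choose $c$ with $\psi(y_0)<|c|<\eta$. The image of $\{\psi<|c|\}$ in the Berkovich space of $Y$ is open and contains the center. It therefore contains the Gauss point of radius $|a|$ for small $a\in C^\times$. Let $y$ be a geometric point above this Gauss point with $\psi(y)<|c|$.

Let $g$ be generated by $1,w_1/a,\dots,w_n/a$, and form $\cL'$ as in \eqref{max}. At $y$ it is generated by $c\sigma$ and the elements $c(w_i/a)^\epsilon\sigma$. Their ratios have algebraically independent residues.
\end{proof}

\section{The de Rham lattice}\label{sec3}

Suppose now that $T$ is pulled back from a de Rham local system on a smooth rigid space over $K$. We use the same letters for the pullbacks of $E$ and $\lambda$ to $Y$.

\subsection{Hodge--Tate sections}

We recall the following from \cite[\S7]{Sch13} and \cite[\S2.2]{CS17}. Let $a_1,\dots,a_r$ be the jumps of the Hodge filtration, counted with multiplicity. The horizontal sections of $E\otimes\cO\mathbb B^+_{\mathrm{dR}}$ form a lattice
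\[
\Xi\subset T\otimes\mathbb B_{\mathrm{dR}}.
\]
Locally in the $v$-topology there is a basis $(v_i)$ of $T\otimes\mathbb B^+_{\mathrm{dR}}$ such that $(\xi^{a_i}v_i)$ is a basis of $\Xi$. The spans of the $v_i$ with $a_i\leq j$ give the Hodge--Tate filtration of $T\otimes\hO$. Its $j$-th graded piece is $\gr^jE\otimes\hO$. Taking determinants of its quotients gives a surjection
\[
Q(T)\otimes\hO\longrightarrow\lambda\otimes\hO.
\]

On $\tY$ the local system is trivial. Choose a basis $(e_i)$ of $\Bp(C)^r$ such that the lattice $\Xi_0$ at $y_0$ has basis $(\xi^{a_i}e_i)$. The induced basis of $Q(C^r)$ gives sections $z_0,\dots,z_N$ that generate $\lambda\otimes\hO$ on $\tY$. We number them so that $z_0$ comes from $\bigotimes_j\bigwedge_{a_i\geq j}e_i$. Then $z_0$ is the only one that does not vanish at $y_0$. Put
\[
\|z\|=\max_{\alpha\geq1}|z_\alpha/z_0|\in[0,\infty].
\]

\subsection{Teichm\"uller coordinates}

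Fix $0\neq\delta\in\varpi\cO_C^\flat$ and put $\tau=\xi/[\delta]$. Consider tuples $x=(x_{ijl})$ indexed by the triples with $a_i>a_j$ and $0\leq l<a_i-a_j$. Put
\[
u(x)=1+\sum_{i,j,l}[x_{ijl}]\tau^lE_{ij},
\]
where $E_{ij}$ sends $e_j$ to $e_i$ and kills the other basis vectors. We call $x$ a \emph{coordinate tuple} if $\Xi=u(x)\Xi_0$. We write $\|x\|=\max|x_{ijl}|$.

\begin{lemma}\label{coordinates}
\leavevmode
\begin{enumerate}
\item Coordinate tuples with entries in $\hO^\flat$ exist $v$-locally on $\{z_0\neq0\}$.
\item At a geometric point with $\|z\|\leq1$, every coordinate tuple satisfies $\max_{i,j}|x_{ij0}|=\|z\|$.
\item Let $x,x'$ be coordinate tuples at a geometric point, with $\|x\|,\|x'\|\leq|p|$. Then $\|x-x'\|\leq|p|\max(\|x\|,\|x'\|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Locally write $\Xi=h\Xi_0$ with $h\in\mathrm{GL}_r(\mathbb B^+_{\mathrm{dR}})$. Since $z_0\neq0$, the matrix $h$ lies in the open Bruhat cell. So $h=uh'$, where $u-1$ has nonzero entries only in positions with $a_i>a_j$, and $h'$ has nonzero entries only in positions with $a_i\leq a_j$. The matrix $h'$ stabilizes $\Xi_0$.

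We may also multiply $u$ on the right by $1+bE_{ij}$ for any $b\in\xi^{a_i-a_j}\mathbb B^+_{\mathrm{dR}}$. This adds $b$ to $u_{ij}$, and otherwise changes only entries $u_{i'j}$ with $a_{i'}>a_i$. The map $\sharp\colon\hO^\flat\to\hO$ is a surjection of $v$-sheaves, so every entry locally has a Teichm\"uller expansion modulo any given power of $\tau$. Induction on $a_i-a_j$ now puts $u$ in the form $u(x)$.

(2) The $x_{ij0}^\sharp$ are the standard coordinates of the Hodge--Tate flag in the open cell. They and the $z_\alpha/z_0$ are integral polynomials in one another, without constant terms.

(3) Write $C'$ for the field of the point. Let $A\subset\Bp(C')$ be the ring of series $\sum_l b_l\tau^l$ with $b_l\in W(\cO_{C'}^\flat)$. Then
\[
A\simeq W(\cO_{C'}^\flat)[[\tau]]/([\delta]\tau-p+[\varpi]),\qquad A/\tau A=\cO_{C'}.
\]
It follows that $A\cap\tau^l\Bp(C')=\tau^lA$ for all $l$. Since $\varpi$ divides $\delta$, there is a ring homomorphism
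\[
A\longrightarrow(\cO_{C'}^\flat/\varpi)[[\tau]],\qquad[b]\longmapsto b.
\]

We may assume that $x,x'$ are not both zero. Choose $b\in C'^\flat$ with $|b|=\max(\|x\|,\|x'\|)$, and write
\[
u(x)^{-1}u(x')=1+[b]h,\qquad h\in M_r(A).
\]
The homomorphism above kills $[b]$, so it sends $h_{ij}$ to $\sum_l((x'_{ijl}-x_{ijl})/b)\tau^l$. On the other hand, $1+[b]h$ stabilizes $\Xi_0$, so $h_{ij}\in\tau^{a_i-a_j}A$. Hence every $(x'_{ijl}-x_{ijl})/b$ is divisible by $\varpi$.
\end{proof}

\begin{proposition}\label{fiber}
The set $F=\{y\in[\tY]:\Xi_y=\Xi_0\}$ is compact, and every neighborhood of $F$ contains a well for $\lambda$.
\end{proposition}

\begin{proof}
Put $V=\{\|z\|<|p|\}$. It lies in the quasi-compact open subset of $\tY$ where $|z_\alpha|\leq|pz_0|$ for all $\alpha\geq1$. On an affinoid perfectoid $v$-cover of that subset there is a coordinate tuple, and its entries are bounded. Multiplying $\delta$ by $b$ multiplies $x_{ijl}$ by $b^l$. We may therefore choose $\delta$ so small that
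\[
|x_{ijl}|<|p|^3\qquad\text{for all }l\geq1.
\]

For a geometric point $y$ of $V$, put
\[
\mathfrak r(y,R)=\sum_{i,j,l}R\,x_{ijl}^\sharp,
\]
where $x$ is any coordinate tuple at $y$ with $\|x\|\leq|p|$. By Lemma \ref{coordinates}(3), this module is independent of $x$ for every $R$. By Lemma \ref{descent}, $\mathfrak r+Rc$ is a semipositive function on $V$ for each $c\in C^\times$. By Lemma \ref{coordinates}(2),
\[
\|z\|\leq|\mathfrak r|\leq\max(\|z\|,|p|^3).
\]

Let $0<|c|<\eta<|p|^3$. Define
\[
\cL=\sum_{\alpha\geq1}Rz_\alpha+(\mathfrak r+Rc)z_0\ \text{ over }V,\qquad
\cL=\sum_{\alpha\geq1}Rz_\alpha\ \text{ over }\{\|z\|>|p|^3\}.
\]
These agree on the overlap and give a semipositive metric on $\lambda$ over $\tY$. On $V$ we have $|\cL/z_0|=\max(|\mathfrak r|,|c|)$. The set $W_\eta=\{|\mathfrak r|\leq\eta\}$ is closed in the compact set $\{\|z\|\leq|p|^3\}$, so it is a well. The $W_\eta$ decrease to $F$ as $\eta\to0$, and the claim follows by compactness.
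\end{proof}

\section{$F$-isocrystals on a closed Newton stratum}\label{sec4}

Let $X$ be a smooth formal $\cO_K$-scheme, and let $T$ be a crystalline local system on $X_\eta$ with $F$-isocrystal $\cE$.

\subsection{Splitting the slope filtration}

We use three facts about $F$-isocrystals with $\overline\QQ_p$-coefficients on a smooth proper connected variety over a finite field.
\begin{itemize}
\item An object of rank one has a tensor power that is constant \cite[Lem.~6.1]{Abe18b}.
\item An irreducible object becomes pure after a constant twist \cite{Abe18a,AE19}.
\item The underlying isocrystal of a pure object is semisimple \cite[Thm.~4.3.1]{AC18}.
\end{itemize}

\begin{definition}
We call $\cE$ \emph{hereditarily semisimple} if its pullback to every smooth projective variety over a finite field that maps to $X_s$ is semisimple as an isocrystal.
\end{definition}

\begin{lemma}\label{semisimple}
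The $F$-isocrystal $\cE$ is hereditarily semisimple in each of the following cases:
\begin{enumerate}
\item $\cE$ is pure;
\item $X$ is proper, $X_C$ is connected, and $T[1/p]$ is semisimple on $X_C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Purity is preserved by pullback, which gives (1). For (2), it suffices to show that $\cE$ itself is semisimple as an isocrystal. It is then isomorphic, as an isocrystal, to the sum of its irreducible $F$-constituents, and (1) applies to a twist of each of them.

After enlarging $K$, choose $x\in X(\cO_K)$. Let $\Pi$ be the fundamental group of $X_C$ at $x$. The comparison isomorphism $\cE_x\otimes\Bd\simeq T_x\otimes\Bd$ is compatible with tensor constructions. By \cite[Cor.~C]{GR} in degree zero, it identifies the $\Bd$-span of the horizontal sections of any tensor construction with the $\Bd$-span of its $\Pi$-invariants.

Let $\cF$ be the socle of the isocrystal $\cE$, and let $d$ be its rank. Frobenius pullback is an autoequivalence of the category of isocrystals \cite[\S4]{Ogu84}, so $\cF$ is stable under Frobenius. Hence some power of $\det\cF$ is spanned by a horizontal section of the corresponding power of $\bigwedge^d\cE$. It follows that $\cF_x\otimes\Bd$ is $\Pi$-stable.

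By semisimplicity there is a $\Pi$-equivariant projector onto $\cF_x\otimes\Bd$. It belongs to $\End(\cE)\otimes\Bd$, where $\End$ denotes endomorphisms of the isocrystal. The conditions that an endomorphism have image in $\cF_x$ and be the identity on $\cF_x$ are linear, so they also have a solution in $\End(\cE)$. Thus the socle is a direct summand, and $\cF=\cE$.
\end{proof}

\begin{proposition}\label{split}
Assume that $\cE$ is hereditarily semisimple. Let $Z\subset X_s$ be a closed subscheme, proper over $k$, on which the Newton polygon of $\cE$ is constant. Then $\cE|_Z$ is a direct sum of isoclinic $F$-isocrystals.
\end{proposition}

\begin{proof}
Choose a surjection $Z'\to Z$ with $Z'$ smooth and projective \cite{dJ96}. On $Z'$ there is a slope filtration \cite[Cor.~4.2]{Ked22}. Each of its steps
\[
0\to\cE'\to\cE|_{Z'}\to\cE''\to0
\]
splits as a sequence of isocrystals. So $\Hom(\cE'',\cE|_{Z'})\to\End(\cE'')$ is a surjection of $\varphi$-modules. On each component of $Z'$, its kernel $\Hom(\cE'',\cE')$ embeds in a stalk, and hence has no slope zero. The identity therefore has a unique Frobenius-invariant lift. This splits the slope filtration on $Z'$.

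At each closed point, the resulting idempotents are the slope projectors. Their two pullbacks to $Z'\times_ZZ'$ thus agree at all closed points, and so are equal \cite[Thm.~4.1]{Ogu84}. They descend to $Z$ by proper descent \cite[Thm.~4.6]{Ogu84}.
\end{proof}

\subsection{Flat frames}

\begin{construction}\label{FF}
Let $S=\Spa(A,A^+)$ be an affinoid perfectoid space over $X_C$. Evaluating $\cE$ on $\mathrm A_{\mathrm{crys}}(A^+)$ gives a $\varphi$-module, and hence a vector bundle $\cV$ on the Fargues--Fontaine curve of $S^\flat$. Its completion along the divisor given by $S$ is $\Xi$, and its restriction to that divisor is $E\otimes A$. We need three properties.
\begin{enumerate}
\item The crystalline comparison isomorphism identifies $\cV$ with $T\otimes\cO$ away from the divisor. So $\cV$ is the modification of $T\otimes\cO$ by $\Xi$.
\item At a geometric point, $\cV$ is isomorphic to the bundle attached to the stalk of $\cE$ at the specialization of that point \cite[\S11.1]{FF18}. Thus $(T,\Xi)$ determines the Newton polygon there.
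\item If $S$ maps to the open tube of a closed subscheme $Z\subset X_s$, then $\cV$ depends functorially on $\cE|_Z$.
\end{enumerate}
To see (3), work locally with a smooth lift of $X_s$ over $W(k)$, and lift the map from a reduction of $A^+$ to $W(A^{\flat+})$. Equations of $Z$ become topologically nilpotent. So the locus $p[\varpi]\neq0$ in $\Spa W(A^{\flat+})$ maps to the tube of $Z$ in the lift, and $\cV$ is obtained by pulling back $\cE$ from that tube.
\end{construction}

\begin{construction}\label{frames}
Let $Z$ be as in Proposition \ref{split}. Let $D=\bigoplus_sD_s$ be the slope decomposition of the stalk of $\cE$ at a point $\zeta\in Z(\bar k)$, and let $J=\operatorname{Aut}(D,\varphi)$, a $p$-adic Lie group.

Over the tube of $Z$ we have $\cV=\bigoplus_s\cV_s$, where $\cV_s$ is isomorphic at every geometric point to the semistable bundle $\cV(D_s)$. By \cite[Thm.~II.2.19]{FS21}, the tuples of isomorphisms $\cV_s\simeq\cV(D_s)$ form a pro-\'etale $J$-torsor $\cP$ over the tube. We call its sections \emph{frames}. A frame induces an isomorphism $E\otimes\hO\simeq D\otimes\hO$.

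Over the tube of $\zeta$, Construction \ref{FF}(3) gives a canonical frame. It induces the trivialization of $E$ by horizontal sections.
\end{construction}

The $\cV_s$ are also the graded pieces of the Harder--Narasimhan filtration of $\cV$. So the torsor $\cP$ depends only on $(T,\Xi)$. The splitting is needed to turn a frame into a trivialization of $E$.

\section{Proof of Theorem \ref{A}}\label{sec5}

\subsection{Bigness}

We prove a more general statement, in which $X$ need not be proper.

\begin{theorem}\label{peak}
Let $X$ be a smooth formal $\cO_K$-scheme, and let $T$ be a crystalline local system on $X_\eta$ whose $F$-isocrystal is hereditarily semisimple. Let $f\colon Y\to X_C$ be a morphism from a smooth proper connected rigid space of positive dimension. If $\theta\circ df$ is injective at one point, then $f^*\lambda$ has a semipositive metric over $\tY$ with a peak. In particular, it is big.
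\end{theorem}

\begin{proof}
\emph{Step 1: the base point.} The specializations of the points of $f(Y)$ form the image $Z_0$ of the special fiber of a proper formal model of $Y$. So $Z_0$ is a proper closed subscheme of $X_{\bar k}$. Choose a Newton polygon that is maximal among those occurring on $Z_0$, and let $Z\subset Z_0$ be the locus where it occurs. By the Grothendieck--Katz specialization theorem, $Z$ is closed. We enlarge $K$ so that $Z$ is defined over $k$.

The preimage $U\subset Y$ of the tube of $Z$ is a nonempty open subset of the Berkovich space of $Y$. The locus where $\theta\circ df$ is not injective is Zariski closed and nowhere dense. We can thus choose $y_0\in\tY(C)$ above a point of $U$ where $\theta\circ df$ is injective. Let $\zeta\in Z(\bar k)$ be its specialization, and let $D$, $J$ and $\cP$ be as in Construction \ref{frames}.

\emph{Step 2: the local period map.} Choose an open polydisc $B\subset Y$, centered at the image of $y_0$, that maps to the tube of $\zeta$. In the canonical frame, the line $\lambda\subset Q(E)$ defines the period map
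\[
B\longrightarrow\mathbf P(Q(D)\otimes C).
\]
It is immersive at the center. After shrinking $B$, we may assume that it is a locally closed immersion.

Let $v_0\in Q(D)\otimes C$ be the image of $z_0(y_0)$ under the canonical frame. Fix a basis of $Q(D)\otimes C$ in which $\|v_0\|=1$. Choose concentric polydiscs $B_0\subset B_1\subset B$, with $B_0$ open and $B_1$ closed. By compactness of $B_1\setminus B_0$, there is $\kappa\in(0,1)$ with the following property:
\begin{equation}\label{local}
\begin{gathered}
\text{if the period line at a point of $B_1$ contains a vector $v$}\\
\text{with $\|v-v_0\|<\kappa$, then that point lies in $B_0$.}
\end{gathered}
\end{equation}
Choose $c\in C^\times$ with $|c|<\kappa$. Choose a compact open subgroup $J_0\subset J$ that acts on $Q(D)\otimes C$ by matrices congruent to $1$ modulo $c$.

\emph{Step 3: extending it around the fiber.} Let $F$ be as in Proposition \ref{fiber}. By Construction \ref{FF}(2), the Newton polygon is constant on $F$, so $F$ lies over $U$. Regard $F$ as a spatial diamond, the limit of its quasi-compact open neighborhoods. The pair $(T,\Xi)$ is constant on $F$, and hence so is $\cP$. The canonical frame at $y_0$ therefore extends to a section of $\cP$ over $F$.

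The space $\cP/J_0$ is separated and \'etale over the tube. So its section over $F$ extends to a section $s$ over an open neighborhood $V\subset[\tY]$ of $F$ \cite[Prop.~14.9]{Sch17}. We shrink $V$ so that $z_0$ generates $\lambda$ on it.

At a geometric point $y$ of $V$, choose a frame lifting $s(y)$. Let $v\in Q(D)\otimes C_y$ be the image of $z_0(y)$ under this frame. Put
\[
g(y,R)=Rc+\sum_\beta R\,(v-v_0)_\beta,
\]
where the sum runs over the coordinates in our fixed basis. For $j\in J_0$ we have
\[
jv-v_0=j(v-v_0)+(j-1)v_0.
\]
So $g(y,R)$ does not depend on the frame. By Lemma \ref{descent}, $g$ is a semipositive function on $V$. It satisfies $|g|(y_0)=|c|<\kappa$.

\emph{Step 4: a well over a polydisc.} By Proposition \ref{fiber} and Lemma \ref{cut}(2), there is a well $W\subset V$ on which $|g|<\kappa$. Write $\widetilde B$, $\widetilde B_0$, $\widetilde B_1$ for the preimages of the three polydiscs in $[\tY]$. Let $V_B\subset V\cap\widetilde B$ be the locus where $s$ is the class of the canonical frame. It is open and closed in $V\cap\widetilde B$, and it contains $y_0$. By \eqref{local},
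\[
W\cap V_B\cap\widetilde B_1=W\cap V_B\cap\widetilde B_0.
\]
The left side is compact, and the right side is open in $W$. By Lemma \ref{cut}(1), this set is a well. It lies over $B$, so Propositions \ref{disc} and \ref{big} finish the proof.
\end{proof}

\subsection{General type and ampleness}

In this subsection $X$ is proper, $X_C$ is connected of positive dimension, and $\cE$ is hereditarily semisimple.

\begin{proposition}\label{general}
If $\theta$ is injective at one point, then $X_C$ is bimeromorphic to a projective variety of general type.
\end{proposition}

\begin{proof}
Let $H=\gr Q(E)$ be the Higgs bundle of $Q(T)$. It contains $\lambda$ as its top graded piece. Its Higgs field is nilpotent, so there is a largest $a\geq0$ for which the iterate
\[
\lambda\otimes\mathcal T_{X_\eta}^{\otimes a}\longrightarrow H
\]
is nonzero. The image is killed by the Higgs field. Let $d$ be its generic rank.

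On a smooth modification $X_1\to X_\eta$ defined over $K$, the determinant of this image saturates to a line subbundle $M^{-1}\subset\bigwedge^dH$, again killed by the Higgs field. Taking exterior powers of the map above gives a nonzero map
\[
\lambda^d\otimes M\longrightarrow(\Omega^1_{X_1})^{\otimes ad}.
\]

The associated graded of the de Rham comparison isomorphism \cite[\S7]{Sch13} identifies $\bigwedge^dQ(T)\otimes\hO$ with the kernel of the Higgs field on $\bigwedge^dH\otimes\gr^0\cO\mathbb B_{\mathrm{dR}}$. Thus $M^{-1}\otimes\hO$ is a subbundle of $\bigwedge^dQ(T)\otimes\hO$. Dually, $M$ is generated by finitely many sections on the tower trivializing $T$, so it has a semipositive metric. Apply Theorem \ref{peak} to $X_{1,C}\to X_C$. Tensor products of semipositive metrics preserve peaks, so $\lambda^d\otimes M$ is big. In particular $a>0$.

Since $\lambda$ is big, there is a smooth projective variety $X_2$ over $C$ that has a smooth common modification with $X_{1,C}$. Pull $\lambda^d\otimes M$ back to this modification, push it forward to $X_2$, and take the reflexive hull. By GAGA this is a big algebraic line bundle inside $(\Omega^1_{X_2})^{\otimes ad}$. A smooth projective variety with such a subsheaf is of general type \cite[Thm.~7.11]{CP19}.
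\end{proof}

\begin{proposition}\label{ample}
If $\theta$ is injective at every point, then $\lambda$ is ample.
\end{proposition}

\begin{proof}
We show by induction on the dimension that $\lambda$ is ample on every closed analytic subspace $Y\subset X_C$. By \cite[\S3.1]{Con06}, we may assume that $Y$ is reduced and irreducible, of dimension $d>0$.

Let $\pi\colon Y'\to Y$ be a resolution. By Theorem \ref{peak}, $\pi^*\lambda$ is big. The sheaf $\pi_*\cO_{Y'}/\cO_Y$ has support of dimension less than $d$, which is projective by induction. So its twists by $\lambda^j$ have $O(j^{d-1})$ sections. It follows that some positive power $L$ of $\lambda$ has a nonzero section on $Y$.

Let $\Delta$ be the zero divisor of this section. By induction $L|_\Delta$ is ample. Hence the maps $H^1(Y,L^{j-1})\to H^1(Y,L^j)$ are surjective for large $j$, and so eventually bijective. Then $H^0(Y,L^j)\to H^0(\Delta,L^j)$ is surjective, and $L^j$ is globally generated.

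The resulting morphism to projective space has no positive-dimensional fiber, since $\lambda$ is big on a resolution of every positive-dimensional subvariety. It is therefore finite, and $\lambda|_Y$ is ample. Finally, ampleness descends from $C$ to $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The case of dimension zero is trivial. Otherwise $\cE$ is hereditarily semisimple by Lemma \ref{semisimple}(2). Now apply Theorem \ref{peak} to $Y=X_C$, together with Propositions \ref{general} and \ref{ample}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
By \cite[Thm.~B]{GR}, the torsion-free quotient of $R^if_{\eta,*}\ZZ_p$ is crystalline. It is associated with relative crystalline cohomology and its Hodge filtration. The stalks of this $F$-isocrystal are crystalline cohomology groups of smooth proper varieties over finite fields. These are pure of weight $i$: this is \cite{KM74} in the projective case, and the general case follows by pulling back to a projective alteration. Lemma \ref{semisimple}(1) and Proposition \ref{general} apply.
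\end{proof}

\section{Proof of Theorem \ref{B}}\label{sec6}

Put $n=\dim Y$, and suppose that $Y$ is not bimeromorphic to a projective variety. Then the differentials of its meromorphic functions span a subspace of generic rank less than $n$ in $\Omega^1_Y$. This remains true on a finite \'etale cover. Passing to one, we may assume that the differential Galois group $G$ is connected. An ideal as in the theorem on a Galois cover gives one on $Y$, by summing its conjugates.

Let $P\to Y$ be the flat $G$-torsor attached to $E$, and let $\mathcal H\subset\mathcal T_P$ be its horizontal distribution. We regard $G$-invariant distributions on $P$ as subbundles of the Atiyah bundle $\mathcal T_P/G=\mathfrak g\oplus\mathcal H$ on $Y$. We freely remove nowhere dense Zariski closed subsets of $Y$ when discussing them.

The filtration gives a $G$-equivariant map $\Pi_0\colon P\to\mathrm{Fl}_0$ to a flag variety. By assumption, $d\Pi_0$ is generically injective on $\mathcal H$. Inductively, let $\mathrm{Fl}_{l+1}$ be the Grassmann bundle of $n$-planes in the tangent bundle of $\mathrm{Fl}_l$, and define
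\[
\Pi_{l+1}=(\Pi_l,d\Pi_l(\mathcal H))\colon P\dashrightarrow\mathrm{Fl}_{l+1}.
\]
These are $G$-equivariant meromorphic maps to projective varieties. Their kernels $\mathcal K_l=\ker d\Pi_l$ decrease. Fix $l$ with $\mathcal K_l=\mathcal K_{l+1}$, and put
\[
\mathfrak h=(\mathcal K_l+\mathcal H)\cap\mathfrak g.
\]

\begin{lemma}
The subbundle $\mathfrak h$ extends to a flat ideal of $\mathfrak g$ on $Y$.
\end{lemma}

\begin{proof}
Choose local coordinates $t_\alpha$ on $\mathrm{Fl}_l$ such that $dt_1,\dots,dt_n$ are independent on $\mathcal H$. For a local section $u$ of $\mathcal H$ we have
\[
u(t_\alpha)=\sum_{i=1}^nb_{\alpha i}\,u(t_i),
\]
where the $b_{\alpha i}$ are pulled back from $\mathrm{Fl}_{l+1}$. A section $w$ of $\mathcal K_{l+1}$ kills all the $t_\alpha$ and $b_{\alpha i}$. Applying $w$ to this equation gives
\[
[w,u](t_\alpha)=\sum_{i=1}^nb_{\alpha i}\,[w,u](t_i).
\]
Hence $[\mathcal K_{l+1},\mathcal H]\subset\mathcal K_l+\mathcal H$. As $\mathcal H$ is integrable and $\mathcal K_l=\mathcal K_{l+1}$, the sum $\mathcal K_l+\mathcal H$ is stable under brackets with $\mathcal H$.

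These brackets define the connection on $\mathfrak g$, so $\mathfrak h$ is flat. It is defined by meromorphic conditions, so its saturation is a coherent subsheaf of $\mathfrak g$ on $Y$. This subsheaf is stable under the connection, and is thus a flat subbundle. It corresponds to a $G$-stable subspace of $\operatorname{Lie}G$, which is an ideal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
On $\mathfrak g$, the map $d\Pi_0$ is, up to sign, the projection to $\End(E)/\Fil^0$. Since $\mathcal K_l\subset\mathcal K_0$, we have $d\Pi_0(\mathfrak h)\subset d\Pi_0(\mathcal H)$. Griffiths transversality gives $\mathfrak h\subset\Fil^{-1}\End(E)$.

Let $\Sigma\subset\mathrm{Fl}_l$ be the Zariski closure of the image of $\Pi_l$. By Rosenlicht's theorem, there are finitely many $G$-invariant rational functions on $\Sigma$ whose differentials cut out the tangent spaces of the orbits on a dense open subset. Their pullbacks to $P$ descend to meromorphic functions on $Y$.

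By our assumption on $Y$, at a general point there is a nonzero $u\in\mathcal H$ that kills all these functions. Then $d\Pi_l(u)$ is tangent to a $G$-orbit, so $u-\gamma\in\mathcal K_l$ for some $\gamma\in\mathfrak g$. Thus $\gamma\in\mathfrak h$ and $d\Pi_0(\gamma)=d\Pi_0(u)\neq0$. Hence $\mathfrak h$ does not lie in $\Fil^0\End(E)$.
\end{proof}

\end{document}
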